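# The sharp regularity threshold in the mesoscopic central limit theorem for circular β-ensembles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Laplace transforms of linear statistics of the circular β-ensemble converge to their Gaussian limits for every β>0, at every mesoscopic scale, under the optimal Sobolev condition on the test function. The condition is $H^{1/2}$ for β<4, $H^{1/2}$ with a logarithmic weight for β=4, and $H^{1-2/\beta}$ for β>4. Convergence under this condition also holds at the global scale and for the Sine$_\beta$ process. In particular, the strong Szegő theorem holds on all of $H^{1/2}$ exactly when β<4. The conjectured range was β≤2.

## 1. Introduction

The ensemble CβE$_N$ consists of $N$ points on $\mathbb T=\mathbb R/2\pi\mathbb Z$ with density proportional to $\Delta=\prod_{j<k}|e^{i\theta_j}-e^{i\theta_k}|^\beta$. Test functions are real unless stated otherwise. On $\mathbb T$, the symbols $\int f$, $\|f\|_q$ and $\hat f_k$ refer to the measure $d\theta/2\pi$. Put
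$$S_N(f)=\sum_j f(\theta_j),\qquad X_N(f)=S_N(f)-N\int f,\qquad \sigma(f)^2=\sum_{k\in\mathbb Z}|k||\hat f_k|^2 .$$
For compactly supported $w$ on $\mathbb R$, put $w_L(\theta)=w(L\theta)$ for $|\theta|\le\pi$, and
$$\hat w(\xi)=\frac1{2\pi}\int_{\mathbb R} w(x)e^{-ix\xi}dx,\qquad \|w\|_{1/2}^2=\int_{\mathbb R}|\xi||\hat w(\xi)|^2d\xi .$$

### Previous results

Lambert [L] proved that $\mathbb E e^{X_N(w_L)}\to\exp(\|w\|^2_{1/2}/\beta)$ for every β>0, provided that $w\in C_c^{3+\varepsilon}$, $L\to\infty$ and $L(\log N)^3/N\to0$. The strongest related results I know are the following.

* **β≤2.** Gorbunov [G] proved convergence of Laplace transforms for all $H^{1/2}$ functions, at the global scale and for Sine$_\beta$. His estimates also cover all mesoscopic scales.
* **All β, global scale.** Johansson [J1, J2] proved convergence of Laplace transforms for $C^{1+\varepsilon}$ functions. Feng, Tian and Wei [FTW] proved convergence in law for $W^{1,p}$, $p>1$.
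* **All β, Sine$_\beta$.** The central limit theorem is known for $C^4_c$ (Leblé [Le]) and for $C_c^{3+\varepsilon}$ [L].
* **β=4, global scale.** Jiang and Matsumoto [JM] proved convergence in law when $\sum|k|\log(1+|k|)|\hat f_k|^2<\infty$.

In Remark 1.3 of the published version of [L], Lambert gave an $H^{1/2}$ counterexample at β=4 and conjectured that $H^{1/2}$ suffices if and only if β≤2; see the account in [G, §1.2].

### New results

Define
$$A(t)=1+\int_1^{\max(t,1)}u^{-4/\beta}\,du .$$
For large $t$, $A(t)$ is of order $1$ if β<4, of order $\log t$ if β=4, and of order $t^{1-4/\beta}$ if β>4. The function $A$ is nondecreasing, and $A(t)/t$ decreases to $0$.

Put $\omega(\xi)=1+|\xi|A(|\xi|)$. Let $\mathcal H_\beta(\mathbb R)$ and $\mathcal H_\beta(\mathbb T)$ be the spaces with squared norms $\int_{\mathbb R}\omega|\hat w|^2$ and $\sum_k\omega(k)|\hat f_k|^2$. Thus $\mathcal H_\beta=H^{1/2}$ for β<4 and $\mathcal H_\beta=H^{1-2/\beta}$ for β>4.

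**Theorem 1 (limit theorem).** Let β>0 and $t\in\mathbb C$.

(a) If $w\in\mathcal H_\beta(\mathbb R)$ has compact support, $L\to\infty$ and $N/L\to\infty$, then
$$\mathbb E\,e^{tX_N(w_L)}\to\exp\big(t^2\|w\|_{1/2}^2/\beta\big).$$

(b) If $f\in\mathcal H_\beta(\mathbb T)$, then $\mathbb E\,e^{tX_N(f)}\to\exp(t^2\sigma(f)^2/\beta)$.

(c) Let $(x_k)$ be the Sine$_\beta$ process of intensity one, and let $w$ be as in (a). As $\ell\to\infty$, the Laplace transform of $\sum_k w(x_k/\ell)-\ell\int_{\mathbb R}w$ converges to the limit in (a).

For β<4, the Sobolev hypothesis only asks that the limiting variance be finite. For β≥4 it is sharp at every scale, even for convergence in law.

**Theorem 2 (sharpness).** Let β≥4, and let $L=L(N)\ge1$ satisfy $N/L\to\infty$; the choice $L\equiv1$ is allowed. Let $\varepsilon(\xi)>0$ be continuous and tend to $0$ as $|\xi|\to\infty$. There is a function $w\in H^{1/2}$, supported in $[-1,1]$, such that:

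* $\int_{\mathbb R}\varepsilon\,\omega\,|\hat w|^2<\infty$;
* $w$ is Hölder continuous of every order $s<1-2/\beta$;
* the sequence $X_N(w_L)$ is not tight.

Both theorems rest on a non-asymptotic estimate.

**Theorem 3 (coupling).** For each β>0, one can realise all the ensembles CβE$_N$ on one probability space, together with a centred linear Gaussian field $G$ on $H^{1/2}(\mathbb T)$ of variance $\frac2\beta\sigma(f)^2$, so that the following holds. Let $1\le L\le N$, and let $f\in H^{1/2}(\mathbb T)$ be supported in an arc of length $2\pi/L$. Then for all $p\ge2$,
$$\|X_N(f)-G(f)\|_{L^p}\le C_\beta\,p\,\mathcal E(f),$$
where
$$\mathcal E(f)^2=A(N/L)\sum_k\min\Big(\frac{k^2}N,N\Big)|\hat f_k|^2+\sum_{|k|>N}|k||\hat f_k|^2 .$$

The new range in Theorem 1 is β>2; for β≤2 it follows from [G]. Theorem 2 extends Lambert's counterexample to all β≥4 and all scales, and identifies the exact threshold. We do not improve the known error rates for smooth test functions.

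The exponent $1-2/\beta$ is the one suggested by the Forrester–Haldane term $x^{-4/\beta}\cos2\pi x$ in the pair correlation of Sine$_\beta$. The leading asymptotics of that function were recently determined by Assiotis [A]; we do not use them. For the Gaussian β-ensemble, the preprint [Z] states a central limit theorem in $H^{1/2+\varepsilon}$ for all β. By Theorem 2, the circular analogue is false for β>4. We prove nothing about the Gaussian ensemble.

**Method.** We use the Killip–Nenciu model [KN] and the Prüfer phases of Killip and Stoiciu [KS], and condition on half of the Verblunsky coefficients. The conditional mean of $X_N(f)$ is explicit. We estimate it scale by scale, in the spirit of the martingale treatment of the sine-Gordon model in [LRV], and this produces the factor $A$. The conditional fluctuation is controlled by a Poincaré inequality for the phase (§3). At frequencies above $N$, we combine this with a localised form of Johansson's loop equation [J2] (§5).

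Constants $C,c>0$ depend only on β. For a vector $v$, $|v|$ is its Euclidean norm and $|v|_\infty$ its maximum norm.

## 2. Prüfer phases

Put $b_n=\beta n/2$. Let $\eta,\alpha_1,\alpha_2,\dots$ be independent, with $\eta$ uniform on $[0,2\pi)$ and $\alpha_n$ of density $\frac{b_n}{\pi}(1-|\alpha|^2)^{b_n-1}$ on the unit disc. Let $\mathcal F_n$ be generated by $\eta,\alpha_1,\dots,\alpha_{n-1}$. Define
$$\psi_1(\theta)=\theta+\eta,\qquad \psi_{n+1}=\psi_n+\theta-2\arg(1-\alpha_ne^{i\psi_n}).$$
Then $e^{i\psi_n(\theta)}=B_n(e^{i\theta})$, where
$$B_1=e^{i\eta}z,\qquad B_{n+1}=z\,\frac{B_n-\bar\alpha_n}{1-\alpha_nB_n}.\tag{1}$$
Each $B_n$ is a Blaschke product of degree $n$ vanishing at $0$. So $\psi_n'>0$, and $\psi_n-n\theta$ is periodic. For $1\le j\le N$ and real $\tau$, put
$$\theta_j(\tau)=\psi_N^{-1}(2\pi j+\tau),\qquad \mu_j(\tau)=\theta_j'(\tau)=1/\psi_N'(\theta_j(\tau)).$$

We use the following form of the Killip–Nenciu theorem.

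**(KN)** *For each fixed $\tau$, the measure $\sum_j\mu_j(\tau)\delta_{\theta_j(\tau)}$ on $\mathbb T$ has CβE$_N$ support and, independently, Dirichlet$(\beta/2,\dots,\beta/2)$ weights.*

For $\tau=0$ this measure has Schur function $B_N/z$. By (1) and Geronimus' theorem, its Verblunsky coefficients are $-\bar\alpha_{N-1},\dots,-\bar\alpha_1,e^{i\eta}$, so the statement is [KN, Proposition 4.2]. The general case follows because the law-preserving substitution $(\eta,\alpha_n)\mapsto(\eta-\tau,e^{i\tau}\alpha_n)$ turns $\psi_N$ into $\psi_N-\tau$ modulo $2\pi$.

We realise CβE$_N$ as $\theta_j=\theta_j(0)$. A change of variables gives
$$\int h\,\psi_N'=\frac1{2\pi}\int_0^{2\pi}\sum_jh(\theta_j(\tau))\,d\tau.\tag{2}$$

For deterministic $a\in\mathbb R^N$ and $q\ge1$,
$$\Big\|\sum_j a_j(N\mu_j-1)\Big\|_{L^q}\le Cq|a|,\qquad \Big\|\sum_j a_j^2N\mu_j\Big\|_{L^q}\le C(|a|^2+q|a|_\infty^2).\tag{3}$$
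To see this, write $\mu_j=\xi_j/\sum_k\xi_k$, with independent Gamma variables $\xi_j$ of shape β/2 and mean one. Then $N\mu_j=\mathbb E[\xi_j\mid\mu]$. Jensen's and Bernstein's inequalities bound the first norm by $C(\sqrt q|a|+q|a|_\infty)$, which implies both estimates.

For $f\in C^1$, define
$$G_n(f)=\int f\,(\psi_n'-n)=-\int f'\,(\psi_n-n\theta).$$
This is an $(\mathcal F_n)$-martingale. Let $Q(u)=\sum_{m\ne0}e^{imu}/(im)$ be the periodic function equal to $\pi-u$ on $(0,2\pi)$. Since $S_N(f)$ is the Stieltjes integral of $f$ against $\lfloor\psi_N/2\pi\rfloor$,
$$X_N(f)=G_N(f)-\int f'\,Q(\psi_N),\qquad\text{so}\qquad |X_N(f)-G_N(f)|\le\pi\|f'\|_1.\tag{4}$$

Fix θ and condition on $\mathcal F_n$. By rotation invariance, the variables $\alpha_le^{i\psi_l(\theta)}$, $l\ge n$, are independent and have the laws of the $\alpha_l$. With $(x)_k$ the rising factorial, $\mathbb E|\alpha_l|^{2k}=k!/(b_l+1)_k$. The Chu–Vandermonde identity therefore gives, for $m\ge1$,
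$$\mathbb E\Big(\frac{1-\bar\alpha_l}{1-\alpha_l}\Big)^m=\sum_{k=0}^m\frac{(-m)_k(m)_k}{k!\,(b_l+1)_k}=\prod_{a=1}^m\frac{b_l+1-a}{b_l+a}.$$
Put $\Psi_n=\psi_n+(N-n)\theta$. We obtain
$$\mathbb E[e^{im\psi_N}\mid\mathcal F_n]=\gamma_{m,n}e^{im\Psi_n},\qquad\gamma_{m,n}=\prod_{l=n}^{N-1}\prod_{a=1}^{|m|}\frac{b_l+1-a}{b_l+a}.\tag{5}$$
In particular, $\gamma_{1,n}\asymp(n/N)^{2/\beta}$.

Fix an integer $K_0$ with $b_{K_0}\ge4$, and a large $N_0\ge2K_0$. For $N\ge N_0$, write
$$K=\lceil N/2\rceil,\qquad [Z]_p=\|Z-\mathbb E[Z\mid\mathcal F_K]\|_{L^p}.$$
This is a seminorm, and $[Z]_p\le2\|Z\|_{L^p}$. Statements involving $K$ or $[\,\cdot\,]_p$ assume $N\ge N_0$.

**Lemma 4.** Let $Q_n(u)=\sum_{m\neq0}\gamma_{m,n}e^{imu}/(im)$. For $n\le K$ we have $\|Q_n\|_{C^2}\le C(n/N)^{2/\beta}$. Moreover,
$$\mathbb E[X_N(f)\mid\mathcal F_K]=G_K(f)-\int f'\,Q_K(\Psi_K)\tag{6}$$
for $f\in C^1$, and
$$\mathbb E[X_N(f)\mid\mathcal F_K]=\int f\,(\psi_K'-K)\big(1+Q_K'(\Psi_K)\big)+N\int f\,Q_K'(\Psi_K)\tag{7}$$
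for bounded measurable $f$.

*Proof.* We have
$$\frac{|b+1-a|}{b+a}=1-\frac{\min(2a-1,2b+1)}{b+a}.$$
So every factor in (5) has modulus at most one. For fixed $a$, the product over $K\le l<N$ has modulus at most $\exp(-c\min(a,N^2/a))$. If $N_0$ is large, this is at most $e^{-4/a}$ for all $a,N\ge N_0$. Hence $|\gamma_{m,n}|\le C|m|^{-4}\gamma_{1,n}$, which gives the $C^2$ bound.

Formula (6) follows from (4) and (5). Integration by parts gives (7) for $f\in C^1$, and a monotone class argument extends it. ∎

## 3. A Poincaré inequality for the phase

**Lemma 5.** Let $K_0\le n<n'\le2n$, and condition on $\mathcal F_n$. Let Φ be a bounded real $C^1$ function of $\alpha_n,\dots,\alpha_{n'-1}$. Suppose that its differential has the form
$$d\Phi=\int\Gamma\cdot d\psi_{n'}$$
for a uniformly bounded random function Γ on $\mathbb T$. Here $d$ acts on the variables $\alpha_l$, and the integral is over θ. Then, for the conditional law and all $p\ge2$,
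$$\|\Phi-\mathbb E\Phi\|_{L^p}\le Cp\,n^{-1/2}\,\big\|\,\|\Gamma\|_2\big\|_{L^p}.$$

*Proof.* Write $\rho_l=|\alpha_l|^2$, $\bar\partial_l=\partial/\partial\bar\alpha_l$ and
$$d_l=\bar\partial_l\,\mathbb E[\Phi\mid\mathcal F_{l+1}]=\mathbb E[\bar\partial_l\Phi\mid\mathcal F_{l+1}].$$
The derivatives of $\psi_{n'}$ are bounded by a multiple of $\prod_{l=n}^{n'-1}(1-\rho_l)^{-1}$, which is square integrable because $b_l\ge4$. This justifies the interchange and shows that
$$\Sigma=\sum_{l=n}^{n'-1}\mathbb E\big[(1-\rho_l)|d_l|^2\big]$$
is finite.

The Hessian of $-(b_l-1)\log(1-|\alpha|^2)$ is at least $2(b_l-1)/(1-|\alpha|^2)$ times the identity. Applying the Brascamp–Lieb variance inequality [BL] to each martingale increment gives $\operatorname{Var}\Phi\le C\Sigma/n$.

We bound Σ by duality. Put $u_l=(1-\rho_l)\bar d_l$ and $Y_l=\sum_{k=n}^{l-1}u_k\bar\partial_kB_l$. The function $Y_l$ is $\mathcal F_l$-measurable, is holomorphic near the closed disc, and vanishes at $0$. On the circle, $\bar\partial_kB_l=iB_l\,\bar\partial_k\psi_l$. Therefore
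$$\Sigma=\mathbb E\sum_lu_l\bar\partial_l\Phi=\mathbb E\int\Gamma\,\frac{Y_{n'}}{iB_{n'}}\le\big(\mathbb E\|\Gamma\|_2^2\big)^{1/2}\big(\mathbb E\|Y_{n'}\|_2^2\big)^{1/2}.\tag{8}$$

Differentiating (1) gives
$$\frac{Y_{l+1}}z=-u_l+W_l-u_l\frac{\alpha_lB_l}{1-\alpha_lB_l},\qquad W_l=\frac{(1-\rho_l)Y_l}{(1-\alpha_lB_l)^2}.$$
The last two terms vanish at $0$, so they are orthogonal to the constant $u_l$. The powers of $B_l$ are orthonormal. Hence
$$\|Y_{l+1}\|_2^2\le|u_l|^2+\Big(\|W_l\|_2+|u_l|\sqrt{\tfrac{\rho_l}{1-\rho_l}}\Big)^2\le\frac{\|W_l\|_2^2+2|u_l|^2}{1-\rho_l}.$$
The angular average of $|1-\alpha_l|^{-4}$ is $(1+\rho_l)/(1-\rho_l)^3$. Thus
$$\mathbb E\Big[\frac{\|W_l\|_2^2}{1-\rho_l}\,\Big|\,\mathcal F_l\Big]=\Big(\frac{2b_l}{b_l-2}-\frac{b_l}{b_l-1}\Big)\|Y_l\|_2^2\le\Big(1+\frac Cn\Big)\|Y_l\|_2^2 .$$
There are at most $n$ steps, and $Y_n=0$. So
$$\mathbb E\|Y_{n'}\|_2^2\le C\sum_l\mathbb E\frac{|u_l|^2}{1-\rho_l}=C\Sigma.$$
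By (8), $\Sigma\le C\,\mathbb E\|\Gamma\|_2^2$. This proves the case $p=2$.

For general $p$, let $m$ be a median of Φ, and apply the case $p=2$ to $\operatorname{sgn}(\Phi-m)|\Phi-m|^{p/2}$. This variable has median zero, so its second moment is at most twice its variance. Hence
$$\mathbb E|\Phi-m|^p\le Cp^2n^{-1}\,\mathbb E\big[|\Phi-m|^{p-2}\|\Gamma\|_2^2\big].$$
Hölder's inequality finishes the proof. ∎

From now on we use microscopic derivatives: $\dot g=g'/N$ and $\nabla_j=N^{-1}\partial/\partial\theta_j$.

**Lemma 6 (small scales).** For symmetric real $R\in C^1(\mathbb T^N)$ and $p\ge2$,
$$[R]_p\le Cp\,\Big(\big\||\nabla R|\big\|_{L^p}+\sqrt p\,\big\||\nabla R|_\infty\big\|_{L^p}\Big).$$

*Proof.* Let $R_\tau$ and $\nabla R_\tau$ denote the values at the configuration $(\theta_j(\tau)-\tau/N)_j$. By (KN) and rotation invariance, this configuration is CβE$_N$, with independent Dirichlet weights $\mu_j(\tau)$. Put $\bar R=\frac1{2\pi}\int_0^{2\pi}R_\tau\,d\tau$. Since
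$$\frac{d}{d\tau}R_\tau=\sum_j\nabla_jR_\tau\,(N\mu_j(\tau)-1),$$
estimate (3) gives $\|R-\bar R\|_{L^p}\le Cp\,\||\nabla R|\|_{L^p}$.

Implicit differentiation in the $\alpha_l$ gives $d\theta_j(\tau)=-\mu_j(\tau)\,(d\psi_N)(\theta_j(\tau))$. By (2), $\bar R$ satisfies the hypothesis of Lemma 5 with $n=K$, $n'=N$ and
$$\Gamma(\theta_j(\tau))=-N\nabla_jR_\tau\qquad(0\le\tau<2\pi).$$
Again by (2),
$$\frac1N\|\Gamma\|_2^2=\frac1{2\pi}\int_0^{2\pi}\sum_jN\mu_j(\tau)(\nabla_jR_\tau)^2\,d\tau .$$
Now apply Lemma 5 and the second estimate in (3) with $q=p/2$. ∎

**Lemma 7 (large scales).** Let $1\le L\le N$, and let $g$ be bounded and supported in an arc of length $C/L$. For $q_K=Q_K$ or $q_K=Q_K'$, and $p\ge2$,
$$\Big\|\int g\,q_K(\Psi_K)\Big\|_{L^p}\le Cp\,\sqrt{A(N/L)/N}\;\|g\|_2 .$$

*Proof.* Let $q_n$ be $Q_n$ or $Q_n'$ accordingly. By (5), $Z_n=\int g\,q_n(\Psi_n)$ is a martingale for $n\le K$. Put $n_0=\min(K,\max(K_0,\lceil L\rceil))\asymp L$ and $n_{j+1}=\min(2n_j,K)$, stopping at $K$.

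By Lemma 4 and Cauchy–Schwarz,
$$|Z_{n_0}|\le C(L/N)^{2/\beta}L^{-1/2}\|g\|_2\le C\sqrt{A(N/L)/N}\,\|g\|_2 .$$
Apply Lemma 5 with $\Gamma=g\,q'_{n_{j+1}}(\Psi_{n_{j+1}})$. For every $p\geq 2$, the conditional $L^p$ norm of $Z_{n_{j+1}}-Z_{n_j}$ is at most $p\,v_j$, where
$$v_j=Cn_j^{-1/2}(n_j/N)^{2/\beta}\|g\|_2$$
is deterministic. The conditional Laplace transform of this increment is therefore at most $e^{Ct^2v_j^2}$ for $|t|v_j\le c$. Multiplying these bounds gives $\|Z_K-Z_{n_0}\|_{L^p}\le Cp(\sum_j v_j^2)^{1/2}$. Finally,
$$N\sum_jv_j^2\le C\|g\|_2^2\sum_j(N/n_j)^{1-4/\beta}\le CA(N/L)\|g\|_2^2.\qquad∎$$

**The Gaussian field.** Apply Lemma 5 with $\Gamma=-f'$ on successive dyadic ranges. For $f\in C^1$, the martingale $G_n(f)$ then converges to a limit $G(f)$, and
$$\|G(f)-G_n(f)\|_{L^p}\le Cp\,n^{-1/2}\|f'\|_2\qquad(n\ge K_0).\tag{9}$$
Also $G_n(f)=\mathbb E[G(f)\mid\mathcal F_n]$ for all $n$, and $\|G(f)\|_{L^2}\le C\|f'\|_2$.

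Let $f$ be a trigonometric polynomial. Lemma 6 gives $[X_N(f)]_2=O(N^{-1/2})$. Together with (6), (9) and Lemma 7 for $L=1$, this shows that $X_N(f)\to G(f)$ in $L^2$. By the classical central limit theorem for trigonometric polynomials [J1, JM], $G(f)$ is centred Gaussian with variance $\frac2\beta\sigma(f)^2$. By density this holds for all $f\in C^1$, and $G$ extends to $H^{1/2}$. This Gaussian limit of the phases goes back to Chhaibi and Najnudel [CN]; see also [Li].

## 4. Positive statistics

Put $r=e^{-1/N}$, and let $P_r$ be the Poisson kernel.

**Lemma 8.** Let $N\ge1$ and $p\ge1$.

(a) If $g\ge0$ is bounded, then $\|S_N(g)\|_{L^p}\le C(N\|g\|_1+p\|g\|_\infty)$.

(b) Suppose that $N\|f\|_2^2+\sigma(f)^2\le C$, $|g|\le|f|$ and $N\|g\|_1\le Cp$. Then $\|X_N(g)\|_{L^p}\le C'p$.

*Proof.* We first show that, for $g\ge0$,
$$\mathbb E\,e^{S_N(g)}\le\exp\Big(CN\int(e^{2g}-1)\Big).\tag{10}$$
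By monotone convergence we may assume that $g$ is bounded. Put $u=e^g-1$ and $h=e^{\beta/2}P_r*u$.

Fix all points except $\theta_j$, and let $H(z)=\prod_{k\ne j}|z-e^{i\theta_k}|^\beta$. We have $|re^{i\theta}-e^{iy}|^2\ge r|e^{i\theta}-e^{iy}|^2$, and $H$ is subharmonic. Hence
$$H(e^{i\theta})\le e^{\beta/2}H(re^{i\theta})\le e^{\beta/2}(P_r*H)(\theta),$$
so that $\int uH\le\int hH$. Replacing one factor at a time gives
$$\mathbb E\prod_j(1+u(\theta_j))\le\mathbb E\prod_j(1+h(\theta_j))\le\mathbb E\,e^{S_N(h)}.$$
By (4) and conditional Jensen, the right side is at most
$$\exp\Big(N\int h+\pi\|h'\|_1+\sigma(h)^2/\beta\Big).$$
Here $\|h'\|_1\le CN\|u\|_1$ and $\sigma(h)^2\le CN\|u\|_2^2$. Since $u+u^2\le e^{2g}-1$, (10) follows.

For (a), apply (10) to $g/\|g\|_\infty$ and use Markov's inequality.

For (b), the Hausdorff–Young and Hölder inequalities give, for $q\ge3$,
$$\|f\|_q\le\Big(\sum_k(N+|k|)|\hat f_k|^2\Big)^{1/2}\Big(\sum_k(N+|k|)^{-\frac q{q-2}}\Big)^{\frac{q-2}{2q}}\le C\sqrt q\,N^{-1/q}.$$
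The final bound also holds for $q=2$. Expanding the exponential gives $N\int(e^{2|g|}-1)\le Cp$. Thus $\mathbb Ee^{S_N(|g|)}\le e^{Cp}$, which implies (b). ∎

## 5. Frequencies above $N$

Fix a compactly supported orthonormal $C^2$ wavelet, and periodise it. Index the wavelets $\chi_I$ by dyadic arcs $I$, and normalise them to have supremum norm of order one. An arc of *level* $l$ has length $2\pi2^{-l}$. Each $\chi_I$ has mean zero and is supported in an arc $I^*$ of length at most $C|I|$.

We use the standard norm equivalence [M, Chapter 3]: for $f=\hat f_0+\sum c_I\chi_I$,
$$\sum_{k\ne0}|k|^{2s}|\hat f_k|^2\asymp\sum_I|I|^{1-2s}c_I^2,\qquad s=0,\tfrac12,1.\tag{11}$$

Applied directly to $S_N(f)$, Lemma 6 costs a full derivative of $f$. The next lemma avoids this loss by first integrating by parts.

**Lemma 9.** Let $p\ge2$ and $\lambda=2^l/N\ge1$. Let $f=\sum c_I\chi_I$ be a sum over arcs of level $l$, with $\sum c_I^2\le1$ and $|c_I|\le1/(\lambda p)$. Then
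$$[S_N(f)]_p\le Cp\,\lambda^{-1/20}.$$

*Proof.* Write $S=S_N$, $g^2=\sum c_I^2\mathbf 1_{I^*}$ with $g\ge0$, and $T=S(g^2)^{1/2}$. Integrating each wavelet gives $F\in C^2$ with $\dot F=f$ and
$$\lambda|F|+|f|+\lambda^{-1}|\dot f|\le Cg,\qquad g\le\frac C{\lambda p},\qquad N\int g^2\le\frac C\lambda .$$
By Lemma 8(a),
$$\|T\|_{L^p}\le C\lambda^{-1/2}.\tag{12}$$

*Step 1: a local loop equation.* For a vector field $V$ on $\mathbb T^N$, put $\delta(V)=\sum_j\nabla_jV_j+V\cdot\nabla\log\Delta$. Since $\Delta\in W^{1,1}$, for $H$ and $V$ of class $C^1$ we have
$$\mathbb E[H\delta(V)]=-\mathbb E[V\cdot\nabla H].\tag{13}$$

Let
$$\kappa(\theta)=\frac1N\,\frac{e^{i\theta}+r}{e^{i\theta}-r},\qquad\phi=\operatorname{Re}\kappa=P_r/N.$$
Then $\phi(\theta)\asymp(1+N^2\theta^2)^{-1}$ on $[-\pi,\pi]$, and $|\dot\kappa|+|\ddot\kappa|\le C\phi$. Write $\kappa_x,\phi_x$ for the translates by $x\in\mathbb T$. In this proof, $dx$ denotes the multiple of Lebesgue measure for which $\int\phi_x(\theta)^2dx=1$. Its total mass is of order $N$, and $\int\phi_x(\theta)\,dx\le C$.

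Put $s_x=S(\kappa_x)$ and $v_x=(\phi_x(\theta_j))_j$. Note that
$$S(\phi_x)\le|s_x|,\qquad|\nabla_js_x|\le C\phi_x(\theta_j).$$
The function $k=N\kappa_x$ satisfies
$$(k(\theta)-k(y))\cot\tfrac{\theta-y}2=i\,(1-k(\theta)k(y)),\qquad k'=\tfrac i2(1-k^2).$$
Summing over pairs of points and taking real parts gives
$$\delta(v_x)=(1-\tfrac\beta2)S(\dot\phi_x)+\tfrac\beta4\operatorname{Im}(s_x^2).\tag{14}$$

Extend $G_N$ and $G$ complex-linearly. Since $N\int\kappa=1$ and $\|\kappa'\|_1\le C$, (4) gives a constant $C_1\ge1$ with
$$|s_x-G_N(\kappa_x)|\le C_1.\tag{15}$$

*Step 2: a decomposition.* Let $\Lambda=4C_1\lambda^{1/5}$. Fix a smooth $\zeta:\mathbb C\to[0,1]$ equal to $1$ on the unit disc and to $0$ outside the disc of radius 2. Put $\zeta_x=\zeta(s_x/\Lambda)$ and
$$U_x=\delta(\zeta_xv_x)=\zeta_x\delta(v_x)+\Lambda^{-1}(D\zeta)(s_x/\Lambda)\big[S(\phi_x\dot\kappa_x)\big].$$
Both $\zeta_x$ and $U_x$ vanish when $|s_x|>2\Lambda$. By (14),
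$$|U_x|\le C\Lambda^2,\qquad|\nabla_jU_x|+|\nabla_j\zeta_x|\le C\Lambda\,\phi_x(\theta_j).\tag{16}$$

Define
$$V=\int\zeta_x\,S(F\phi_x)\,v_x\,dx,\qquad h_x=f\phi_x^2+F\phi_x\dot\phi_x.$$
Then $v_x\cdot\nabla S(F\phi_x)=S(h_x)$ and $\int h_x\,dx=f$. Consequently
$$S(f)=\delta(V)+R,\qquad R=\int\big[(1-\zeta_x)S(h_x)-S(F\phi_x)U_x\big]dx.\tag{17}$$
The function $R$ is symmetric and $C^1$.

*Step 3: the gradient of $R$.* Put
$$e_j=|\dot f(\theta_j)|\int_{|s_x|>\Lambda}\phi_x(\theta_j)^2dx,\qquad y_j=\int_{|s_x|\le2\Lambda}S(g\phi_x)\phi_x(\theta_j)\,dx.$$
We have $|\dot h_x|\le|\dot f|\phi_x^2+Cg\phi_x$. The functions $h_x$, $F\phi_x$ and $f\phi_x+F\dot\phi_x$ are bounded in modulus by $Cg\phi_x$. Differentiating (17) and using (16) gives
$$|\nabla_jR|\le e_j+C\Lambda^2g(\theta_j)+C\Lambda y_j.$$
Also $|V_j|\le Cy_j/\lambda$.

Clearly $e_j\le C/p$ and $y_j\le C\Lambda\|g\|_\infty$. Two applications of Cauchy–Schwarz give
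$$|y|^2\le C\int_{|s_x|\le2\Lambda}S(\phi_x)^2S(g^2\phi_x)\,dx\le C\Lambda^2T^2.$$
Therefore
$$|\nabla R|\le|e|+C\Lambda^2T,\qquad|\nabla R|_\infty\le C/p,\qquad|V|\le C\Lambda T/\lambda.\tag{18}$$

*Step 4: the term $e$.* Define $a\geq0$ by $a(x)^2=\lambda^2\sup_\theta g(\theta)^2\phi_x(\theta)$. Then $a\le C/p$. Since $\phi_x$ varies by a bounded factor on each $I^*$, we also have $\int a^2dx\le C\lambda^2$.

If $|s_x|>\Lambda$, then (15) gives $|G_N(\kappa_x)|-\Lambda/4\ge|s_x|/2$. Hence
$$|e|^2\le C\int_{|s_x|>\Lambda}a(x)^2|s_x|\,dx\le\frac C\Lambda\,\Xi(G_N)^2,$$
where
$$\Xi(G)=\big\|a(x)\,(|G(\kappa_x)|-\Lambda/4)_+\big\|_{L^2(dx)}.$$
The functional Ξ is convex, so $\|\Xi(G_N)\|_{L^p}\le\|\Xi(G)\|_{L^p}$ by conditional Jensen.

There are independent standard complex Gaussians $\xi_k$ with
$$G(\kappa_x)=\frac2N\sum_{k\ge1}r^k\sqrt{2k/\beta}\;\xi_ke^{ikx}.$$
This variable has bounded variance, so $\mathbb E\,\Xi(G)^2\le C\lambda^2e^{-c\Lambda^2}\le C$. Since $kr^{2k}\le CN$, the map $\xi\mapsto G(\kappa_\cdot)$ has norm at most $C$ from $\ell^2$ to $L^2(dx)$. Thus $\Xi(G)$ is a $(C/p)$-Lipschitz function of ξ. Gaussian concentration gives $\|\Xi(G)\|_{L^p}\le C$, and so
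$$\||e|\|_{L^p}\le C\Lambda^{-1/2}.$$

*Step 5: conclusion.* By (12), (18) and Step 4, $\||\nabla R|\|_{L^p}\le C\lambda^{-1/10}$. By (18), $\sqrt p\,|\nabla R|_\infty\le C|\nabla R|^{1/2}$. Lemma 6 now gives
$$[R]_p\le Cp\,\lambda^{-1/20}.$$

The function $Z=\delta(V)=S(f)-R$ is $C^1$, and $|\nabla Z|\le C\lambda T+|\nabla R|$. Take $H=|Z|^{p-2}Z$ in (13) and apply Hölder's inequality:
$$\|Z\|_{L^p}^2\le(p-1)\,\||V|\|_{L^p}\,\||\nabla Z|\|_{L^p}\le Cp\cdot\Lambda\lambda^{-3/2}\cdot\lambda^{1/2}\le Cp\,\lambda^{-4/5}.$$
Since $[S(f)]_p\le2\|Z\|_{L^p}+[R]_p$, the lemma follows. ∎

## 6. Proof of Theorem 3

Each point of CβE$_N$ is uniformly distributed. So for $N<N_0$, the Sobolev bound in the proof of Lemma 8 gives
$$\|X_N(f)\|_{L^p}\le N\|f-\hat f_0\|_p\le C\sqrt p\,\sigma(f).$$
In this case $\sigma(f)\le C\mathcal E(f)$, and the theorem follows.

Let $N\ge N_0$ and write $A=A(N/L)$. Split $f=u+v$, where $v$ is the part of the wavelet expansion with levels $2^l\ge N$. Then $u\in C^2$. Only wavelets meeting the support of $f$ occur in $v$, so both $u$ and $v$ are supported in an arc of length $C/L$. Applying (11) separately to the Fourier modes $|k|\le N$ and $|k|>N$ of $f$ gives
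$$\frac AN\|u'\|_2^2+AN\|v\|_2^2+\sigma(v)^2\le C\mathcal E(f)^2.\tag{19}$$

**Low frequencies.** We claim that
$$\|X_N(u)-G(u)\|_{L^p}\le Cp\sqrt{A/N}\,\|u'\|_2.\tag{20}$$
Normalise so that $\|u'\|_2^2=N$. By (6), (9) and Lemma 7, it suffices to prove $[X_N(u)]_p\le Cp$.

Let $h=\max(-N/p,\min(u',N/p))$. Write $u=u_1+u_2$ with $u_2'=h-\int h$. Since $\|u'-h\|_1\le p\|u'\|_2^2/N$, we have
$$\|u_1'\|_1\le2p,\qquad\|u_1'\|_2^2\le N,\qquad|\dot u_2|\le2/p,\qquad N\int\dot u_2^2\le1.$$
By (4) and (9), $[X_N(u_1)]_p\le Cp$. For $u_2$, we have $|\nabla S_N(u_2)|^2=S_N(\dot u_2^2)$, so Lemmas 6 and 8(a) give $[X_N(u_2)]_p\le Cp$. This proves (20).

**High frequencies.** We claim that
$$\|X_N(v)\|_{L^p}\le Cp\,\big(\sigma(v)+\sqrt{AN}\,\|v\|_2\big).\tag{21}$$
Write $v=\sum c_I\chi_I$ and normalise so that $\sum c_I^2=1$. Then $\sigma(v)\asymp1$ and $N\|v\|_2^2\le C$.

*The conditional fluctuation.* For $I$ of level $l$, put $\lambda_I=2^l/N$. Let $v^*$ be the sum of the terms with $|c_I|>1/(\lambda_Ip)$. Then
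$$N\|v^*\|_1\le C\sum_{|c_I|>1/(\lambda_Ip)}\frac{|c_I|}{\lambda_I}\le Cp,\qquad N\|v^*\|_2^2+\sigma(v^*)^2\le C.$$
Lemma 8(b) gives $\|X_N(v^*)\|_{L^p}\le Cp$.

Lemma 9 applies to each level of $v-v^*$, and its bounds form a geometric series. The wavelet series converges in $L^2(\mathbb T)$, so the corresponding statistics converge in probability. By Fatou's lemma, $[X_N(v)]_p\le Cp$.

*The conditional mean.* Write $v=v_1+v_2$ with $v_1=v\mathbf 1_{|v|>1/p}$. Then $N\|v_1\|_1\le pN\|v\|_2^2\le Cp$. By Lemma 8(b), $X_N(v_1)$ has $L^p$ norm at most $Cp$, and hence so does its conditional mean.

For $v_2$ we use (7). By Lemma 7, the second term of (7) has norm at most $Cp\sqrt{AN}\|v\|_2$. By (2), applied to the ensemble of size $K$, the first term equals
$$\frac1{2\pi}\int_0^{2\pi}\sum_{j=1}^Kv_2(\theta_j(\tau))\Big(1+Q_K'\big(\tau+(N-K)\theta_j(\tau)\big)\Big)\big(1-K\mu_j(\tau)\big)\,d\tau.$$
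For fixed τ, the coefficient of $1-K\mu_j(\tau)$ depends only on the position $\theta_j(\tau)\in\mathbb T$. By (KN), (3) and Lemma 8(a), the $L^p$ norm of this expression is at most
$$Cp\,\|S_K(v_2^2)\|_{L^{p/2}}^{1/2}\le Cp.$$
This proves (21).

Finally, $\|G(v)\|_{L^p}\le C\sqrt p\,\sigma(v)$. Together with (19)–(21), this proves Theorem 3. ∎

## 7. Proof of Theorem 1

Put $\nu=N/L$. The monotonicity of $A(t)$ and of $A(t)/t$ gives
$$\mathcal E(f)^2\le2\sum_k|k|A(|k|/L)|\hat f_k|^2,\qquad\mathcal E(f)^2\le\frac{2A(\nu)}N\|f'\|_2^2.\tag{22}$$
Suppose that $\mathcal E(f_N)\to0$ along a sequence of test functions. By Theorem 3, $\mathbb Ee^{a|X_N(f_N)-G(f_N)|}\to1$ for every $a>0$. By Cauchy–Schwarz, it therefore suffices in (a) and (b) to prove that $\mathcal E\to0$ and that the Gaussian variances converge.

**(b)** Take $L=1$. The second bound in (22) tends to zero for trigonometric polynomials. The first bound extends this to $\mathcal H_\beta(\mathbb T)$ by density.

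**(a)** By dilation, assume that $w$ is supported in $[-1,1]$. The Fourier coefficients of $w_L$ are $L^{-1}\hat w(k/L)$.

Fix $h\in C_c^\infty$ equal to one on $[-2,2]$. For any $w$ supported in $[-2,2]$ we have $\hat w=\hat w*\hat h$, and hence $|\hat w|^2\le C|\hat w|^2*|\hat h|$. Also $\omega(\xi)\le C\omega(\xi')(1+|\xi-\xi'|)^2$. Since $\hat h$ decays rapidly, we get, uniformly in $1\le L\le N$,
$$\mathcal E(w_L)^2+\sigma(w_L)^2\le\frac CL\sum_k\omega(k/L)|\hat w(k/L)|^2\le C\|w\|_{\mathcal H_\beta}^2.\tag{23}$$
For smooth $w$, (22) gives $\mathcal E(w_L)^2=O(A(\nu)/\nu)\to0$, and $\sigma(w_L)^2\to\|w\|^2_{1/2}$ by Riemann sums. Mollification and (23) extend both limits to the given $w$.

**(c)** Let $Z_\ell$ be the Sine$_\beta$ statistic. The process $\sum_j\delta_{N\theta_j/2\pi}$, with $\theta_j\in(-\pi,\pi]$, converges in law to Sine$_\beta$ [KS]. Fix $\ell$ and put $L=N/(2\pi\ell)$. Then $X_N(w_L)\to Z_\ell$ in law for continuous $w$. This extends to our $w$ by approximation in $L^1$, because all the intensities equal one.

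Part (a) holds along every sequence with $L\to\infty$ and $N/L\to\infty$. A diagonal argument thus shows that $Z_\ell$ converges in law to the Gaussian limit. For real $t$, Fatou's lemma gives $\mathbb Ee^{tZ_\ell}\le\liminf_N\mathbb Ee^{tX_N(w_L)}$, and by (a) this stays bounded as $\ell\to\infty$. Uniform integrability gives convergence for all complex $t$. ∎

## 8. Proof of Theorem 2

Let $p_k=\sum_je^{-ik\theta_j}$. We first show that, for β≥4 and $\nu=N/L$ large,
$$\frac1{L^2}\sum_{1\le n\le L}\mathbb E|p_{N-n}|^2\ge c\,\nu A(\nu).\tag{24}$$

For β=4, this follows from the classical form factor of the circular symplectic ensemble [H]:
$$\mathbb E|p_k|^2=\frac k2+\frac k4\sum_{m=1}^k\frac1{N+\frac12-m},\qquad1\le k\le N.$$
Indeed, each term of the sum in (24) is at least $cN\log\nu$.

For β>4, let $1\le n\le N/2$ and $k=N-n$. By (2),
$$\frac1{2\pi}\int_0^{2\pi}e^{i\tau}\sum_je^{-ik\theta_j(\tau)}\,d\tau=\int e^{-ik\theta}\psi_N'e^{i\psi_N}=k\,\widehat{B_N}(k).$$
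So $\mathbb E|p_k|^2\ge k^2\,\mathbb E|\widehat{B_N}(k)|^2$, by (KN) and Jensen's inequality.

Expanding (1) in powers of $B_n$ gives $\mathbb E[\alpha_nB_{n+1}\mid\mathcal F_n]=-z\,\mathbb E|\alpha_n|^2$. Combined with (5), this yields
$$\mathbb E[\alpha_nB_N]=-\gamma_{1,n+1}\,z^{k}\,\mathbb E|\alpha_n|^2.$$
Since $\mathbb E|\alpha_n|^2=1/(b_n+1)$, Cauchy–Schwarz gives
$$\mathbb E|p_{N-n}|^2\ge\frac{(N-n)^2\gamma_{1,n+1}^2}{b_n+1}\ge c\,N^{2-4/\beta}n^{4/\beta-1}.$$
Summing over $n\le L$ proves (24).

Fix an even, nonnegative, nonzero $h\in C_c^\infty(-1,1)$. Then $\hat h\ge c$ on $[-1,1]$. Put
$$w^{(N)}(x)=\frac{h(x)\cos\nu x}{\sqrt{\nu A(\nu)}}.$$
For large ν and $1\le n\le L$, the Fourier coefficient of $w^{(N)}_L$ at $N-n$ is at least $c/(L\sqrt{\nu A(\nu)})$. By rotation invariance,
$$\mathbb EX_N(f)^2=\sum_{k\ne0}|\hat f_k|^2\,\mathbb E|p_k|^2.$$
So (24) gives $\|X_N(w^{(N)}_L)\|_{L^2}\ge c$.

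The functions $w^{(N)}$ are bounded in $\mathcal H_\beta$. Hence $\|X_N(w_L^{(N)})\|_{L^4}\le C$, by Theorem 3 and (23). The Paley–Zygmund inequality gives $c_0>0$ such that
$$\mathbb P\big(|X_N(w^{(N)}_L)|>c_0\big)>2c_0\qquad\text{for all large }N.\tag{25}$$

Let $\mathcal B$ be the Fréchet space of functions supported in $[-1,1]$ for which the following are finite: the $H^{1/2}$ norm, the norm $(\int\varepsilon\omega|\hat w|^2)^{1/2}$, and the $C^s$ norms for all $s<1-2/\beta$. Then $w^{(N)}\to0$ in $\mathcal B$. For the three kinds of norm this follows, respectively, from $A(\nu)\to\infty$, from $\varepsilon\to0$, and from $\sqrt{\nu A(\nu)}\ge\nu^{1-2/\beta}$.

Suppose that $X_N(w_L)$ were tight for every $w\in\mathcal B$. The sets
$$\Big\{w\in\mathcal B:\ \sup_N\mathbb P(|X_N(w_L)|>M)\le c_0\Big\},\qquad M\in\mathbb N,$$
are closed and would cover $\mathcal B$. By Baire's theorem, one of them has an interior point. Taking differences, we get
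$$\sup_N\mathbb P(|X_N(w_L)|>2M)\le2c_0$$
for all $w$ in a neighbourhood of zero. For large $N$ this neighbourhood contains $(2M/c_0)\,w^{(N)}$, which contradicts (25). ∎
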